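# Uniqueness in law for stochastic Volterra, heat and wave equations with elliptic Hölder or Dini noise coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness in law for systems of white-noise equations with a nondegenerate diffusion coefficient. On a compact domain, every positive Hölder exponent suffices for continuous solutions, whatever the causal square-integrable kernel. This removes the "balance condition" for stochastic Volterra equations and the threshold 3/4 for the wave equation. For the heat equation, on the circle or on the whole line, and for fractional Volterra equations, Dini continuity suffices. The proof iterates the weak-error identity of Bonesini, Jacquier and Pannier to all orders.

## 1. Introduction

### 1.1 Setting

Let $E$ be a Polish space with a $\sigma$-finite Borel measure $\mu$. Put $Z=[0,T]\times E$, $dz=dt\,\mu(dx)$ and $Z_{s,t}=(s,t]\times E$. Write $t(z)$ for the time coordinate of $z$. A *kernel* is a Borel map $K:Z\times Z\to\mathbb R^{d\times m}$ such that

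$$K(z,w)=0\ \text{ if }t(w)\ge t(z),\qquad \sup_z\int_Z\big(|K(z,w)|+|K(z,w)|^2\big)\,dw<\infty .$$

We study the $\mathbb R^d$-valued equation

$$X_z=g(z)+\int_Z K(z,w)\big[c(w,X_w)\,dw+\sigma(w,X_w)\,W(dw)\big].\tag{1}$$

Here $g,c,\sigma$ are Borel and $W$ is a finite vector of independent white noises on $Z$. We put $a=\sigma\sigma^\top\in\mathbb R^{m\times m}$.

A *weak solution* is a predictable field $X$, on some filtered space carrying $W$, such that (1) holds almost surely for each $z$. *Uniqueness in law* means equality of finite-dimensional distributions.

If $E$ is a point, (1) is a stochastic Volterra equation. If $K$ is a Green function, (1) is the mild form of an SPDE.

### 1.2 Best previous results

For ordinary SDEs, continuity and ellipticity of $a$ give uniqueness in law [SV]. The corresponding problem for (1) has been solved only in part. Suppose $\sigma$ is $\gamma$-Hölder and $a$ is uniformly elliptic. To our knowledge, the best results are as follows.

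* **Volterra equations.** For the kernel $t^{H-1/2}$ with $H\le 1/2$, Hamaguchi [Ham] proved uniqueness in law under the balance condition $\gamma>1/(1+2H)$. This is also the pathwise threshold of Mytnik and Salisbury [MS]. Hamaguchi raised the question whether the condition can be dropped.
* **Heat equation on the circle.** Bass and Perkins [BP2] treated coefficients depending on smooth averages of the solution. For pointwise coefficients, Han obtained $\gamma>2/3$, including systems [H3], and then every $\gamma>0$ for the *scalar* equation [H4]. Section 1.2 of [H4] conjectures the vector case. It also leaves open Dirichlet and Neumann conditions and fractional Laplacians, for which [H1] needs large exponents.
* **Heat equation on the line.** The known range is that of pathwise uniqueness: $\gamma>3/4$ by Mytnik and Perkins [MP], recently extended to $\gamma=3/4$ [P]. Without ellipticity, uniqueness in law can fail for every $\gamma<3/4$ [MMP].
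* **Wave equation on an interval.** Han [H2] obtained $\gamma>3/4$.

### 1.3 New results

**Theorem 1 (any kernel, any Hölder exponent).** Let $E$ be compact, $\mu$ finite and $g$ bounded. Suppose that on each set $Z\times\{|v|\le R\}$:

* $a$ and $c$ are bounded, and $a$ is uniformly elliptic;
* $a(z,v)$ is $\gamma$-Hölder in $v$, uniformly in $z$, for some $\gamma\in(0,1]$.

Then, for every kernel $K$, all weak solutions of (1) for which $X-g$ is continuous on $Z$ have the same law.

**Theorem 2 (Dini coefficients, and the whole line).** Let $m=d$ and let $K$ be one of the following scalar kernels:

* (H) the Green function of $\partial_t-\frac12\partial_x^2$ on $E=\mathbb R$ or $E=\mathbb R/\mathbb Z$;
* (V) $K(t,s)=(t-s)^{H-1/2}/\Gamma(H+\frac12)$, with $H\in(0,1)$ and $E$ a point.

Suppose that $a$ and $c$ are bounded, $a$ is uniformly elliptic, and $\int_0^1\omega(r)\,dr/r<\infty$, where

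$$\omega(r)=\sup_z\sup_{|v-v'|\le r}\big(\|a(z,v)-a(z,v')\|+|c(z,v)-c(z,v')|\big).$$

Then uniqueness in law holds for (1), for every $g$.

If $\mu(E)<\infty$, the assumptions on $c$ other than measurability can be dropped. Uniqueness then holds among solutions with $\int_Z|c(w,X_w)|^2dw<\infty$ almost surely.

The continuity required in Theorem 1 holds in the usual examples. If the coefficients have linear growth, $E$ is a point, an interval or a circle, and $z\mapsto K(z,\cdot)$ is Hölder into $L^2$, it follows from the standard moment bounds and Kolmogorov's criterion. Weak existence in these examples is classical.

The theorems improve on Section 1.2 in four ways.

1. The balance condition is unnecessary. Every $\gamma>0$ works for every $H$, and also for kernels that are matrix-valued, not monotone, or not of convolution type.
2. For the heat equation on the line with bounded elliptic coefficients, the exponent $3/4$ is replaced by the Dini condition. For example, $\omega(r)=|\log r|^{-1-\varepsilon}$ near $0$ is allowed. The Dini result is new even for the scalar equation on the circle.
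3. The uniqueness conjectured in [H4] for systems holds. Every $\gamma>0$ also works with Dirichlet or Neumann conditions, and for $-(-\Delta)^\alpha$ with $\alpha>1/2$.
4. Every $\gamma>0$ works for the damped or undamped wave equation on an interval.

We do not settle the case of a merely continuous $a$.

### 1.4 Method and credit

Bonesini, Jacquier and Pannier [BJP] study discretisation errors in rough volatility. They take the solution of a Kolmogorov equation in the forward curve $\Theta$ of Viens and Zhang [VZ], and apply Itô's formula along a different process. The error is a difference of covariances multiplied by second derivatives in the kernel direction. They estimate it by repeated Gaussian integration by parts, before taking absolute values.

We apply this identity with a Gaussian Kolmogorov equation, along an arbitrary weak solution, and iterate it $n$ times. One contour shift performs all the integrations by parts at once (Section 2). What remains is essentially the expectation of a Gram determinant under a point process. Sections 3 and 4 bound this quantity in two ways.

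Han [H4] uses a related expansion, to a fixed finite depth, inside a coupling argument. Our comparison of two solutions is in the spirit of [BP1], and signed dual processes for SPDEs appear in [AT]. The log-determinant potential of Section 3 is borrowed from online regression [AW, V]. The localisation adapts that of [SV].

**Notation.** $|\cdot|$ is the Euclidean, Hermitian or Hilbert–Schmidt norm, and $\|\cdot\|$ is the operator norm of a matrix. The product $x\cdot y$ is bilinear.

## 2. The expansion

### 2.1 The martingale problem

Let $\mathcal H=(L^1\cap L^2)(Z;\mathbb R^m)$. For a weak solution with bounded coefficients, set

$$M_t(h)=\int_{Z_{0,t}}h\cdot[c\,dw+\sigma W(dw)].$$

Applying $M_t$ to the rows of $K$, define the forward field

$$\Theta_t(z)=g(z)+M_t(K(z,\cdot)),\qquad\text{so that}\quad X_z=\Theta_{t(z)}(z).\tag{2}$$

With $a_w=a(w,X_w)$ and $c_w=c(w,X_w)$, the following holds.

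> **(MP)** The map $h\mapsto M(h)$ is bounded and linear from $\mathcal H$ to $L^2(\Omega;C[0,T])$. The process $M_t(h)-\int_{Z_{0,t}}h\cdot c_w\,dw$ is a martingale started at $0$, with bracket $\int_{Z_{0,t}}h^\top a_wh\,dw$.

We also use (MP) with other bounded predictable functionals $a_w,c_w$ of the field $X$ defined by (2).

Fix a dense sequence $(h_j)$ in $\mathcal H$. The *law of $M$* is the law of $(M(h_j))_j$ on the canonical space $C[0,T]^{\mathbb N}$, whose filtration we call $(\mathcal F_t)$. By (2), it determines the law of $X$. Since $M_r(h)=M_t(h1_{Z_{0,r}})$ for $r\le t$, its restriction to $\mathcal F_t$ is determined by the numbers $\mathbb E e^{iM_t(h)}$, $h\in\mathcal H$.

Given two solution laws $\mathbb P^1,\mathbb P^2$, we define $M(h)$, $\Theta$ and $X$ on the canonical space as limits in $L^2(\mathbb P^1+\mathbb P^2)$. We choose jointly measurable predictable versions. The same versions then serve for both laws.

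### 2.2 The remainder bound

Fix $s<s'$ and $h\in\mathcal H$. Suppose that $\mathbb P^1$ and $\mathbb P^2$ solve (MP) and agree on $\mathcal F_s$. Suppose also that, for $w\in Z_{s,s'}$,

$$a_w=\sigma_0(w)\big(I+b(w,X_w)\big)\sigma_0(w),\qquad c_w=\sigma_0(w)\,b'(w,X_w).\tag{3}$$

Here $\sigma_0$ and $b$ are symmetric matrices. The functions $\sigma_0,b,b'$ are uniformly bounded. They may be random, provided they are $\mathcal F_s$-measurable.

Assume that $\|b\|\le\theta$ and $|b'|\le\beta\theta$, and that $b$ and $b'$ have moduli of continuity $\omega$ and $\beta\omega$ in their second argument. The constants $\theta,\beta\ge0$ are deterministic, and $\omega$ is a deterministic nondecreasing subadditive Dini modulus.

Put $t_0=s'$ and $t_k=t(z_k)$, and let

$$\Sigma_n=\{\mathbf z\in Z^n:\ s'>t_1>\dots>t_n>s\}.$$

For $\mathbf z\in\Sigma_n$, $\mathbf u\in(0,\infty)^n$ and $\zeta\in(\mathbb C^d)^n$, define

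$$f_\zeta(w)=\sigma_0(w)\Big(h(w)+\sum_{k=1}^nK(z_k,w)^\top\zeta_k\Big),\qquad \lambda_\zeta=\tfrac12|f_\zeta|^2+\beta|f_\zeta|,$$

$$\mathcal A_t(\zeta)=\int_{Z_{t,s'}}|f_\zeta|^2dw+\sum_{k=1}^nu_k|\zeta_k|^2 .$$

Let $A_t$ be the real positive definite $nd\times nd$ matrix of the quadratic part of $\mathcal A_t$. We abbreviate $\mathcal A=\mathcal A_{t_n}$ and $A=A_{t_n}$. Causality of $K$ gives:

$$\text{if }t(w)\ge t_k,\text{ then }f_\zeta(w)\text{ involves only those }(z_l,\zeta_l)\text{ with }l<k.\tag{4}$$

Fix $u_*>0$ and let $\nu(du)=\delta_{u_*}(du)+1_{(0,u_*)}du$. For $\xi\in\mathbb C^d$ put

$$\chi(u_*,\xi)=\theta,\qquad \chi(u,\xi)=C_d\,|\xi|\,u^{-1/2}\omega(\sqrt u)\quad(u<u_*),$$

where $C_d$ is a dimensional constant fixed in the proof below.

**Proposition 3.** For every $n\ge1$,

$$\big|\mathbb E^1e^{iM_{s'}(h)}-\mathbb E^2e^{iM_{s'}(h)}\big|\le2\,\mathbb E^1I_n,$$

where

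$$I_n=\int_{\Sigma_n}d\mathbf z\int\nu^{\otimes n}(d\mathbf u)\,\frac{\det A}{(2\pi)^{nd}}\int_{\mathbb C^{nd}}e^{-\mathcal A(\zeta)/2}\prod_{k=1}^n\chi(u_k,\zeta_k)\,\lambda_\zeta(z_k)\,d\zeta .$$

In particular, if $\mathbb E^1I_n\to0$ for every $h$, then $\mathbb P^1=\mathbb P^2$ on $\mathcal F_{s'}$.

**Proof.** *Step 1: decomposition of the coefficients.* Let $D=-i\nabla$ and $P_u=e^{u\Delta/2}$ on $\mathbb R^d$. For a bounded function $\varphi$ with modulus $\omega$, set

$$\varphi_{u_*}=P_{u_*}(P_{u_*}\varphi),\qquad \varphi_u=-\partial_uP_{2u}\varphi=\sum_{j=1}^dD^jP_u(D^jP_u\varphi)\quad(u<u_*).\tag{5}$$

Derivatives of the Gaussian density have mean zero, and $\omega(r)\le(1+r/\sqrt u)\,\omega(\sqrt u)$. Hence, for $u<u_*$ and a suitable $C_d$,

$$\|\varphi_u\|_\infty\le C\omega(\sqrt u)/u,\qquad \|\xi\cdot DP_u\varphi\|_\infty\le\chi(u,\xi).\tag{6}$$

For matrix-valued $\varphi$ these bounds hold in operator norm. By the Dini condition, $\varphi=\int\varphi_u\,\nu(du)$, with absolute convergence in the supremum norm.

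*Step 2: Itô's formula.* We define functions $F_n$ of $y=(y_1,\dots,y_n)\in(\mathbb R^d)^n$, depending on $(z_k,u_k)_{k\le n}$, starting from $F_0=1$. Write $f_D(w)$ for $f_\zeta(w)$ with each $\zeta_k$ replaced by $-i\nabla_{y_k}$. For $s\le t\le t_n$ let

$$U_n(t,\cdot)=\exp\Big(-\frac12\int_{Z_{t,t_n}}f_D\cdot f_D\,dw\Big)F_n .$$

Explicitly, $U_n(t,y)$ is the mean of $e^{iN_0}F_n(y+N)$, where $(N_0,N)$ is the Gaussian vector

$$\int_{Z_{t,t_n}}\big(h^\top,K(z_1,\cdot),\dots,K(z_n,\cdot)\big)\,\sigma_0\,dW'$$

built from an independent white noise $W'$. Thus $U_n$ solves the Gaussian Kolmogorov equation

$$\partial_tU_n=\frac12\int_Ef_D\cdot f_D\,U_n\,d\mu.$$

With $w=z_{n+1}$ and $u=u_{n+1}$, set

$$F_{n+1}(y,y_{n+1})=\Big[-\tfrac12f_D(w)^\top b_u(w,y_{n+1})f_D(w)+i\,b'_u(w,y_{n+1})\cdot f_D(w)\Big]U_n(t_{n+1},y).$$

For fixed $(\mathbf z,\mathbf u)$, these functions and their $y$-derivatives of each order are bounded by deterministic constants. Put

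$$Y_n=e^{iM_{t_n}(h)}F_n\big(\Theta_{t_n}(z_1),\dots,\Theta_{t_n}(z_n)\big).$$

Apply Itô's formula on $[s,t_n]$ to $e^{iM_t(h)}U_n(t,\Theta_t(z_1),\dots,\Theta_t(z_n))$. The time derivative cancels the part $\sigma_0^2$ of the covariance in (3). Decompose the remaining coefficients by Step 1, and use $X_w=\Theta_{t(w)}(w)$. For $j=1,2$ we obtain

$$\mathbb E^jY_n=\mathbb E^j\Big[e^{iM_s(h)}U_n\big(s,(\Theta_s(z_k))_{k\le n}\big)\Big]+\int_{Z_{s,t_n}}dz_{n+1}\int\nu(du_{n+1})\,\mathbb E^jY_{n+1}.$$

The integral converges absolutely, by (6) and because the coefficients of $f_D$ lie in $L^1\cap L^2$. The first term on the right does not depend on $j$, since its integrand is $\mathcal F_s$-measurable. Subtracting and iterating gives

$$|\mathbb E^1Y_0-\mathbb E^2Y_0|\le2\,\mathbb E^1\int_{\Sigma_n}d\mathbf z\int\nu^{\otimes n}(d\mathbf u)\,\|F_n\|_\infty .\tag{7}$$

*Step 3: the form of $F_n$.* By (4), the operators applied up to and including the insertion of $z_k$ differentiate only in $y_1,\dots,y_{k-1}$. They commute with multiplication by functions of $y_k,\dots,y_n$. We may therefore move all constant-coefficient operators to the left, including the outer operators in (5). This gives a finite sum

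$$F_n=\sum_\alpha p_\alpha(D)\,e^{-\mathcal A(D)/2}\,\Phi_\alpha ,$$

with polynomials $p_\alpha$ and bounded functions $\Phi_\alpha$. Here $e^{-\mathcal A(D)/2}$ is the Fourier multiplier with symbol $e^{-\mathcal A(\xi)/2}$, $\xi\in\mathbb R^{nd}$. Moreover,

$$p(\zeta,y):=\sum_\alpha p_\alpha(\zeta)\Phi_\alpha(y)=\prod_{k=1}^n\Big[-\tfrac12f_\zeta(z_k)^\top\hat b_k\,f_\zeta(z_k)+i\,\hat b_k'\cdot f_\zeta(z_k)\Big].$$

In this formula $\hat b_k=P_{u_k}b(z_k,\cdot)(y_k)$ if $u_k=u_*$, and $\hat b_k=\zeta_k\cdot DP_{u_k}b(z_k,\cdot)(y_k)$ otherwise. The vector $\hat b'_k$ is defined likewise. By (6), for all complex $\zeta$,

$$\sup_y|p(\zeta,y)|\le\prod_k\chi(u_k,\zeta_k)\lambda_\zeta(z_k).\tag{8}$$

*Step 4: a contour shift.* For real $\xi$, write $\mathcal A(\xi)=(\xi-\xi_0)^\top A(\xi-\xi_0)+\min\mathcal A$. For real $\xi,\eta$ we have $\mathcal A(\xi+i\eta)=\mathcal A(\xi)+\eta^\top A\eta$.

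Evaluate the convolution kernel of $p_\alpha(D)e^{-\mathcal A(D)/2}$ at the point $A\eta$. Continue the real quadratic polynomial holomorphically and shift the contour by $i\eta$. This gives

$$\int_{\mathbb R^{nd}}p_\alpha(\xi)\,e^{-\mathcal A(\xi)/2+i\xi^\top A\eta}\,d\xi=e^{i\xi_0^\top A\eta}\int_{\mathbb R^{nd}}p_\alpha(\xi+i\eta)\,e^{-\mathcal A(\xi)/2-\eta^\top A\eta/2}\,d\xi .$$

Consequently,

$$F_n(y)=\frac{\det A}{(2\pi)^{nd}}\iint e^{i\xi_0^\top A\eta}\;p(\xi+i\eta,\,y-A\eta)\;e^{-\mathcal A(\xi+i\eta)/2}\,d\xi\,d\eta .$$

Combine this with (7) and (8). ∎

## 3. The estimate for an arbitrary kernel

**Proposition 4.** Let $\beta=0$, $u_*=1$ and $\omega(r)=\theta r^\gamma$ with $\gamma\in(0,1]$. Suppose that $\int_{Z_{s,s'}}|K(z,w)\sigma_0(w)|^2dw\le\rho^2$ for all $z$. Then $I_n\le(C_0\theta)^n$, where $C_0$ depends only on $d,m,\gamma,\rho$.

**Proof.** Split $e^{-\mathcal A/2}=e^{-\mathcal A/8}e^{-\mathcal A/8}e^{-\mathcal A/4}$. We have $\mathcal A\ge\sum_k u_k|\zeta_k|^2$ and

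$$\chi(u,\xi)e^{-u|\xi|^2/8}\le C\theta u^{\gamma/2-1},\qquad \frac{\det A}{(2\pi)^{nd}}\int e^{-\mathcal A/8}d\zeta\le4^{nd}.$$

Therefore

$$I_n\le(C\theta)^n\int\prod_ku_k^{\gamma/2-1}\,\nu^{\otimes n}(d\mathbf u)\int_{\Sigma_n}\sup_\zeta\Big[e^{-\mathcal A(\zeta)/4}\prod_k|f_\zeta(z_k)|^2\Big]d\mathbf z .$$

We claim that, for every $\varepsilon\in(0,1]$,

$$\int_{\Sigma_n}\sup_\zeta\Big[e^{-\mathcal A(\zeta)/4}\prod_k|f_\zeta(z_k)|^2\Big]d\mathbf z\le\Big(\frac{32m}\varepsilon\Big)^n\prod_k\Big(1+\frac{\rho^2}{u_k}\Big)^{d\varepsilon}.\tag{9}$$

With $\varepsilon=\gamma/(4d)$ the $u$-integrals converge, so (9) proves the proposition.

For $f\in\mathbb C^m$ we have $|f|^2=\sum_e(\operatorname{Re}e\cdot f)_+^2$, where $e$ runs over the $4m$ vectors obtained by multiplying a coordinate vector by $\pm1$ or $\pm i$. Fix such vectors $e_1,\dots,e_n$, and put

$$\Pi_k(\zeta)=\prod_{l\le k}\big(\operatorname{Re}e_l\cdot f_\zeta(z_l)\big)_+^2 .$$

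This is a log-concave function of $\zeta\in\mathbb C^{nd}\cong\mathbb R^{2nd}$.

Let $f^k,\mathcal A^k_t,A^k_t$ be defined like $f,\mathcal A_t,A_t$, with the sum in $f$ restricted to indices $l\le k$. All $n$ terms $u_l|\zeta_l|^2$ are kept. For $s<t\le t_k$ set

$$J_k(t)=(\det A_t^k)^{-\varepsilon}\,\sup_\zeta\,\Pi_k(\zeta)\,e^{-\mathcal A^k_t(\zeta)/4}.$$

This depends on $\mathbf z$ only through $z_1,\dots,z_k$, and it is nondecreasing in $t$. We show that

$$\int_{Z_{s,t_k}}J_{k+1}(t_{k+1})\,dz_{k+1}\le\frac8\varepsilon\,J_k(t_k).\tag{10}$$

We may assume $\Pi_k\not\equiv0$. Fix $t$, let $\zeta^*$ attain the supremum in $J_k(t)$, and write $q(\zeta)=|(A_t^k)^{1/2}(\zeta-\zeta^*)|^2$. Since $-\log\Pi_k$ is convex and $\mathcal A^k_t$ is quadratic, strong convexity gives

$$\Pi_k(\zeta)e^{-\mathcal A^k_t(\zeta)/4}\le\Pi_k(\zeta^*)e^{-\mathcal A^k_t(\zeta^*)/4}\,e^{-q(\zeta)/4}.$$

For $w=(t,x)$, let $G(w)$ be the linear part of $\zeta\mapsto f^k_\zeta(w)$, and let

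$$\ell(w)=\operatorname{tr}\big(G(w)(A^k_t)^{-1}G(w)^\top\big).$$

Then $|f^k_\zeta(w)|^2\le2|f^k_{\zeta^*}(w)|^2+2\ell(w)q(\zeta)$. If $z_{k+1}=w$, then (4) gives $\mathcal A^{k+1}_t=\mathcal A^k_t$ and $f_\zeta(w)=f^k_\zeta(w)$. Since $qe^{-q/4}\le3/2$, it follows that

$$J_{k+1}(t)\le J_k(t)\big(2|f^k_{\zeta^*}(w)|^2+3\ell(w)\big).\tag{11}$$

For almost every $t$, the function $J_k$ and all coefficients of $\mathcal A^k_t$ are differentiable, and $\frac d{dt}\log\det A_t^k=-\int_E\ell(t,x)\mu(dx)$. Use $\zeta^*$ as a competitor in the supremum at times slightly larger than $t$. This gives

$$J_k'(t)\ge J_k(t)\int_E\Big(\tfrac14|f^k_{\zeta^*}(t,x)|^2+\varepsilon\,\ell(t,x)\Big)\mu(dx).$$

The $\mu$-integral of (11) is therefore at most $(8/\varepsilon)J_k'(t)$. Since $J_k$ is nonnegative and nondecreasing, $\int_s^{t_k}J'_k\le J_k(t_k)$. This proves (10).

Iterating (10) yields

$$\int_{\Sigma_n}J_n(t_n)\,d\mathbf z\le(8/\varepsilon)^nJ_0(t_0)=(8/\varepsilon)^n\prod_ku_k^{-d\varepsilon}.$$

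Hadamard's inequality gives $\det A\le\prod_k(u_k+\rho^2)^d$. Summing over the $(4m)^n$ choices of $e_1,\dots,e_n$ proves (9). ∎

## 4. The estimate for heat and fractional kernels

For these kernels we need only $\theta<1$ and the Dini condition.

**Proposition 5.** Let $K$ be as in (H) or (V), let $\sigma_0=I$, and let $\theta<1$. There exist $u_*,\tau>0$ and $\theta_1<1$, depending only on $K,T,d,\theta,\beta,\omega$, such that $I_n\le C_h\theta_1^n$ whenever $s'-s\le\tau$.

Throughout this section $\tau^H\le\min(\frac12,\sqrt{u_*})$, with $H=1/4$ in case (H). Constants $C$ do not depend on $n,\mathbf z,\mathbf u,\zeta,h,u_*,\tau$, or on the parameter $\varepsilon$ introduced below.

### 4.1 Three properties of the kernels

Write $K_z=K(z,\cdot)$. Define a metric $\varrho$ on $\mathbb R\times E$, a dimension $\kappa$ and an operator $L$ as follows.

* In case (H): $\varrho=\max(|t-t'|^{1/4},|x-x'|^{1/2})$, $\kappa=6$ and $L=\partial_t-\frac12\partial_x^2$.
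* In case (V): $\varrho=|t-t'|^H$, $\kappa=1/H$, and $L$ is the causal fractional derivative with symbol $(i\xi)^{H+1/2}$.

In both cases $K$ is the causal fundamental solution of $L$. An open ball $B(z,r)$ has volume at most $Cr^\kappa$. For $r\le R$, an $r$-separated set has at most $C(R/r)^\kappa$ points in any ball of radius $R$.

**(a) Increments.** The standard $L^2$ estimates for these kernels are

$$\|K_z-K_{z'}\|_{L^2(Z)}\le C\varrho(z,z'),\qquad\|K_z\|_{L^2(Z_{t,T})}\le C(t(z)-t)^H\quad(t\le t(z)).\tag{12}$$

**(b) Local dual functions.** For $r\le1/2$, translate and dilate a fixed smooth bump to obtain $\psi_{z,r}$, supported in $B(z,r)$, with $0\le\psi_{z,r}\le1$ and $\psi_{z,r}(z)=1$. Let $\phi_{z,r}=L\psi_{z,r}$. This function vanishes before time $t(z)-r^{1/H}$. If that time is nonnegative, then

$$\int_ZK_{z'}\,\phi_{z,r}\,dw=\psi_{z,r}(z')\qquad(z'\in Z).\tag{13}$$

Scaling gives

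$$|L^*L\psi_{z',R}(w)|\le CR^{-\kappa-2}\big(1+\varrho(z',w)/R\big)^{-\kappa-1}.$$

Indeed, in case (H) the operator $L^*L=-\partial_t^2+\frac14\partial_x^4$ is local. In case (V), $L^*L=|\partial_t|^{2H+1}$ maps a smooth bump to a function that is $O((1+|t|)^{-2H-2})$.

Pairing with $\psi_{z,r}$, we get for $r\le R\le1/2$

$$rR\,\big|\langle\phi_{z,r},\phi_{z',R}\rangle_{L^2(\mathbb R\times E)}\big|\le C(r/R)^{\kappa+1}\big(1+\varrho(z,z')/R\big)^{-\kappa-1}.\tag{14}$$

**(c) An $L^1$ bound.** Let $\varphi=\sum_{k\le n}K_{z_k}\zeta_k$. With norms taken over $Z_{t_n,s'}$,

$$\|\varphi\|_1\le C\sqrt{n\tau}\,\|\varphi\|_2.\tag{15}$$

If $\mu(E)<\infty$, this is Cauchy–Schwarz. If $E=\mathbb R$, let $O$ be the set of points within distance $3$ of the spatial coordinates $x_1,\dots,x_n$ of the $z_k$. Then $|O|\le6n$.

Choose a smooth $\vartheta:\mathbb R\to[0,1]$ that vanishes within distance $1$ of the $x_k$, equals $1$ off $O$, and has first two derivatives bounded by an absolute constant. Then $\vartheta\varphi$ is smooth, decays at spatial infinity, vanishes at time $s'$, and satisfies

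$$(-\partial_t-\tfrac12\partial_x^2)(\vartheta\varphi)=-\partial_x(\vartheta'\varphi)+\tfrac12\vartheta''\varphi .$$

The gradient of the heat kernel at time $t$ has $L^1$ norm $Ct^{-1/2}$. Duhamel's formula therefore gives $\|\vartheta\varphi\|_1\le C\|1_O\varphi\|_1$. Hence $\|\varphi\|_1\le C\|1_O\varphi\|_1$, and Cauchy–Schwarz gives (15).

### 4.2 A scale for each point

Fix $(\mathbf z,\mathbf u)$ and put $r_n=0$. For $k<n$, let $r_k$ be the largest $r\in2^{\mathbb Z}$ such that

$$r^{1/H}\le t_k-t_n\qquad\text{and}\qquad r^2\sum_{l>k:\ z_l\in B(z_k,r)}u_l^{-1}\le1.\tag{16}$$

Call $k$ *active* if $r_k^2>u_k$. Since $r_k\le\tau^H\le\sqrt{u_*}$, an index with $u_k=u_*$ is never active. For $r\le1/2$ define

$$\zeta^\circ_{k,r}=-\int_{Z_{s,s'}}h\,\phi_{z_k,r}\,dw-\sum_{l<k}\psi_{z_k,r}(z_l)\,\zeta_l .$$

For fixed $r$, this depends only on $z_1,\dots,z_k$ and $\zeta_1,\dots,\zeta_{k-1}$.

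**Lemma 6.** There are constants $C,C_1$ such that

$$\det A\le\prod_{k=1}^n(u_k+Cr_k^2)^d,\qquad\sum_{k\text{ active}}r_k^2\,|\zeta_k-\zeta^\circ_{k,r_k}|^2\le C_1\mathcal A(\zeta).$$

**Proof.** We work in $L^2(\mathbb R\times E)\oplus\mathbb R^n$, and write $\mathbf e_k$ for the coordinate vectors of $\mathbb R^n$.

*The determinant.* The matrix $A$ is the Gram matrix of the vectors $v_k=(K_{z_k}1_{Z_{t_n,s'}},\sqrt{u_k}\,\mathbf e_k)$, tensored with $I_d$. Hence $\det A=\prod_k\delta_k^{2d}$, where $\delta_k$ is the distance from $v_k$ to the span of $\{v_l:l>k\}$.

If $k=n$, or if $2r_k$ violates the first condition in (16), then (12) gives $\delta_k^2\le\|v_k\|^2\le u_k+Cr_k^2$.

Otherwise, the sum $Q$ of $u_l^{-1}$ over those $l>k$ with $z_l\in B(z_k,2r_k)$ exceeds $(2r_k)^{-2}$. Subtract from $v_k$ the convex combination of these $v_l$ with weights $(u_lQ)^{-1}$. By (12),

$$\delta_k^2\le Cr_k^2+u_k+Q^{-1}\le u_k+(C+4)r_k^2 .$$

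*The quadratic form.* For active $k$, write $\psi_k=\psi_{z_k,r_k}$ and $\phi_k=\phi_{z_k,r_k}$. Set

$$y_k=r_k\Big(\phi_k,\ \big(-1_{l>k}\,\psi_k(z_l)\,u_l^{-1/2}\big)_{l\le n}\Big),\qquad V=\Big(f_\zeta1_{Z_{t_n,s'}},\ (\sqrt{u_l}\,\zeta_l)_{l\le n}\Big).$$

The vector $V$ has $d$ complex components, and $\|V\|^2=\mathcal A(\zeta)$. By (16), $\phi_k$ vanishes before $t_n$. Thus (13) gives

$$\langle V,y_k\rangle=r_k(\zeta_k-\zeta^\circ_{k,r_k}).$$

By Schur's test for the Gram matrix of the $y_k$, it suffices to show that $\sup_k\sum_j|\langle y_k,y_j\rangle|\le C_1$, where $j$ and $k$ range over active indices.

Active points with the same scale $r$ are $r$-separated. Indeed, if $k<l$ are two such indices, then $r^2/u_l>1$, so (16) forces $z_l\notin B(z_k,r)$.

Fix $k$, put $r=r_k$, and sum over the active $j$ with a given scale $r_j=r'$. Let $\underline r=\min(r,r')$ and $\bar r=\max(r,r')$. Separation and summation over dyadic annuli give

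$$\sum_j\big(1+\varrho(z_k,z_j)/\bar r\big)^{-\kappa-1}\le C(\bar r/\underline r)^\kappa .$$

By (14), the $L^2$ components therefore contribute at most $C\underline r/\bar r$.

The $\mathbb R^n$ components contribute

$$rr'\sum_j\ \sum_{l>\max(j,k)}\psi_k(z_l)\,\psi_j(z_l)\,u_l^{-1}.$$

If $r'\le r$, use $\sum_j\psi_j\le C$ and (16) for $k$. The result is at most $Cr'/r$. If $r'>r$, at most $C$ of the balls $B(z_j,r')$ meet $B(z_k,r)$. Using (16) for each such $j$, the result is at most $Cr/r'$.

The scale $r'$ thus contributes at most $C\underline r/\bar r$ in total. The sum over $r'\in2^{\mathbb Z}$ is bounded independently of $r$. ∎

### 4.3 Proof of Proposition 5

Choose $\varepsilon\in(0,\frac12]$ with $\theta<(1-\varepsilon)^{d+1}$. By (15) and Young's inequality, with norms over $Z_{t_n,s'}$,

$$\beta\|f_\zeta\|_1\le\beta\|h\|_1+C\sqrt{n\tau}\,\big(\|f_\zeta\|_2+\|h\|_2\big)\le\tfrac\varepsilon4\mathcal A(\zeta)+Cn\tau/\varepsilon+C_h .$$

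Write $\frac12\mathcal A=\frac{1-\varepsilon}2\mathcal A+\frac\varepsilon4\mathcal A+\frac\varepsilon4\mathcal A$. Apply the last inequality to one of the small terms and Lemma 6 to the other. With $\varepsilon_1=\varepsilon/(4C_1)$, this gives

$$\begin{aligned}\tfrac12\mathcal A\ \ge\ &(1-\varepsilon)\int_{Z_{t_n,s'}}\lambda_\zeta\,dw+\tfrac{1-\varepsilon}2\sum_ku_k|\zeta_k|^2\\&+\varepsilon_1\sum_{k\text{ active}}r_k^2|\zeta_k-\zeta_{k,r_k}^\circ|^2-\frac{Cn\tau}\varepsilon-C_h .\end{aligned}$$

Insert this and the determinant bound into $I_n$. The scale $r_k$ depends on variables with larger indices. We remove that dependence by summing over all its possible values. The integrand of $I_n$ is then at most

$$C_h\,e^{Cn\tau/\varepsilon}\prod_{k=1}^n\Big[\lambda_\zeta(z_k)\exp\Big(-(1-\varepsilon)\int_{Z_{t_k,t_{k-1}}}\lambda_\zeta\,dw\Big)\Big]N_k,\tag{17}$$

where $N_k=(2\pi)^{-d}\chi(u_k,\zeta_k)\,e^{-(1-\varepsilon)u_k|\zeta_k|^2/2}\,R_k$ and

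$$R_k=\begin{cases}(u_*+C\tau^{2H})^d,&u_k=u_*,\\[4pt] \displaystyle Cu_k^d+C\sum_{r\in2^{\mathbb Z},\ \sqrt{u_k}<r\le\tau^H}r^{2d}\,e^{-\varepsilon_1r^2|\zeta_k-\zeta^\circ_{k,r}|^2},&u_k<u_* .\end{cases}$$

We integrate $N_k$ in $(u_k,\zeta_k)$. The atom $u_k=u_*$ and the term $Cu_k^d$ are Gaussian integrals in $\zeta_k$. For the term of scale $r$, integrate in $u_k$ first:

$$\int_0^{r^2}|\xi|\,u^{-1/2}\omega(\sqrt u)\,e^{-u|\xi|^2/4}\,du\le2\sqrt\pi\,\omega(r)\qquad\text{for all }\xi .$$

The remaining Gaussian integral equals $C\varepsilon^{-d}$, whatever its centre. So, uniformly in all other variables,

$$\begin{aligned}\iint N_k\,d\zeta_k\,\nu(du_k)\le q:={}&\frac{\theta}{(1-\varepsilon)^d}\Big(1+\frac{C\tau^{2H}}{u_*}\Big)^d+C\int_0^{u_*}\frac{\omega(\sqrt u)}u\,du\\&+C\varepsilon^{-d}\sum_{r\in2^{\mathbb Z},\,r\le\tau^H}\omega(r).\end{aligned}$$

By (4), the $k$th square bracket in (17) depends only on $z_k$ and on variables of index less than $k$. Its integral over $z_k\in Z_{s,t_{k-1}}$ is at most $1/(1-\varepsilon)$, because integrating over $E$ leaves an exact derivative in $t_k$.

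Now integrate (17) in the order $(\zeta_n,u_n),\,z_n,\,(\zeta_{n-1},u_{n-1}),\,z_{n-1},\dots$ We obtain

$$I_n\le C_h\Big(\frac{q\,e^{C\tau/\varepsilon}}{1-\varepsilon}\Big)^n .$$

Choose first $u_*$ and then $\tau$ small. By the Dini condition, the base can be brought arbitrarily close to $\theta(1-\varepsilon)^{-d-1}<1$. ∎

## 5. Localisation and proofs of the theorems

**Lemma 7.** Let $\mu(E)<\infty$. Let $w\mapsto w^-$ be a Borel map of $Z$ into itself with $t(w^-)\le t(w)$. Let $\tilde a(w,v,v')$ be Borel, symmetric, bounded, uniformly elliptic and continuous in $(v,v')$. Suppose that (MP) with $c_w=0$ and $a_w=\tilde a(w,X_w,X_{w^-})$ has at most one solution law.

Call a stopping time $S\le T$ *admissible* for a weak solution $X$ of (1) if

* $a(w,X_w)=\tilde a(w,X_w,X_{w^-})$ whenever $t(w)<S$, and
* $\int_{Z_{0,S}}|c(w,X_w)|^2dw$ is a bounded random variable.

If two weak solutions each have an admissible time with $\mathbb P(S<T)\le\varepsilon$, then their laws differ by at most $2\varepsilon$ on every measurable set.

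**Proof.** Take one solution and an admissible $S$. Put

$$\bar M(dw)=1_{t(w)\le S}\,[c\,dw+\sigma W(dw)].$$

By Girsanov's theorem there is a probability $\mathbb Q\sim\mathbb P$ under which every $\bar M(h)$ is a martingale, with

$$\frac{d\mathbb P}{d\mathbb Q}=\exp\Big(\int_{Z_{0,S}}c^\top a^{-1}\bar M(dw)-\frac12\int_{Z_{0,S}}c^\top a^{-1}c\,dw\Big).\tag{18}$$

*Continuation after $S$.* Adjoin an independent $\mathbb R^m$-valued white noise $W'$. For $j\ge1$, define successively on time intervals of length $1/j$

$$M^j(dw)=\bar M(dw)+1_{t(w)>S}\;\tilde a\Big(w,\Theta^j_{(t(w)-1/j)_+}(w),\Theta^j_{(t(w)-1/j)_+}(w^-)\Big)^{1/2}W'(dw).$$

Here $\Theta^j$ and $X^j$ are obtained from $M^j$ by (2). The covariance densities $a^j_w$ of the $M^j$ are uniformly bounded, and $X^j=X$ before $S$. For $t\ge t(z)$,

$$\mathbb E_{\mathbb Q}\big|X^j_z-\Theta^j_{(t-1/j)_+}(z)\big|^2\le C\int_{Z_{(t-1/j)_+,\,t}}|K(z,w)|^2dw\longrightarrow0 .$$

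For each $z$, the sequence $X_z^j$ is also bounded in $L^2$. By continuity of $\tilde a$,

$$\mathbb E_{\mathbb Q}\big|a^j_w-\tilde a(w,X^j_w,X^j_{w^-})\big|\to0\qquad\text{for almost every }w.$$

The bracket increments of $M^j(h)$ are dominated by those of $C\int_{Z_{0,t}}|h|^2$. The laws of the $M^j$ are therefore tight. Let $\tilde{\mathbb P}$ be a subsequential limit.

The maps $h\mapsto M^j(h)$ are bounded uniformly in $j$. So along the subsequence every finite family of processes $M^j(h)$ converges in law, jointly with $(X^j_w,X^j_{w^-})$ for each fixed $w$. Fourth moments are uniformly bounded. Test the martingale identities for $M^j(h)$ and $M^j(h)^2-\int h^\top a^jh$ against bounded continuous functions of the past. They pass to the limit by dominated convergence in $w$.

Thus $\tilde{\mathbb P}$ is the unique solution of the martingale problem in the statement. In particular, it does not depend on $(X,S)$.

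*Domination.* On $\{S=T\}$ we have $M^j=\bar M$ for all $j$. Testing against nonnegative bounded continuous functions gives

$$\mathbb Q(\bar M\in\cdot\,,\ S=T)\le\tilde{\mathbb P}.\tag{19}$$

On the canonical space under $\tilde{\mathbb P}$, define $\mathcal D$ by the right side of (18), with $S,\bar M,a$ replaced by $T,M,\tilde a$. Set $\mathcal D=0$ where $\int_Z|c(w,X_w)|^2dw=\infty$. By localisation and Fatou's lemma, $\tilde{\mathbb E}\mathcal D\le1$.

By (19), elementary approximations of stochastic integrals under $\tilde{\mathbb P}$, evaluated at $\bar M$, also converge in $\mathbb Q$-probability on $\{S=T\}$. On this event, therefore, $d\mathbb P/d\mathbb Q=\mathcal D(\bar M)$, and $X$ equals the canonical field evaluated at $\bar M$. It follows that

$$\mathbb P(X\in\cdot\,,\ S=T)\le\Lambda,$$

where $\Lambda$ is the image of $\mathcal D\,\tilde{\mathbb P}$ under the canonical field. The measure $\Lambda$ has mass at most one and is the same for both solutions. Hence, for every measurable set $B$,

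$$\mathbb P^1(X\in B)+\mathbb P^2(X\notin B)\le1+2\varepsilon.\qquad∎$$

### Proof of Theorem 2

Dividing $X$ by a constant, we may assume that $(1-\theta)I\le a\le I$ for some $\theta\in(0,1)$. Then (3) holds with $\sigma_0=I$, $b=a-I$, $b'=c$ and $\beta=\max(1,\sup|c|/\theta)$. The modulus $\omega$ in the theorem is nondecreasing and subadditive.

Two solution laws agree on $\mathcal F_0$. By Propositions 3 and 5, agreement on $\mathcal F_s$ implies agreement on $\mathcal F_{(s+\tau)\wedge T}$, with $\tau$ independent of $s$. So they agree on $\mathcal F_T$.

For the last assertion, apply Lemma 7 with $\tilde a(w,v,v')=a(w,v)$ and $w^-=w$. The argument just given proves the required uniqueness for (MP) without drift. Let $S$ be the first time at which $\int_{Z_{0,t}}|c(w,X_w)|^2dw$ reaches a level $R$, capped at $T$. This time is admissible, and $\mathbb P(S<T)\to0$ as $R\to\infty$. ∎

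### Proof of Theorem 1

Replace $X$ by $X-g$, and the argument $v$ of the coefficients by $g(w)+v$. This preserves the hypotheses, so we may assume that $g=0$ and that $X$ is continuous.

Let $\pi_R$ be the nearest-point projection of $\mathbb R^d$ onto the closed ball of radius $R$ about $0$. Fix $R>0$, $\delta\in(0,1]$ and an integer $N\ge1$. For $w=(t,x)$ put $w^-=(t^-,x)$, where $t^-$ is the largest multiple of $T/N$ strictly below $t$, and $0^-=0$. Define

$$\tilde a(w,v,v')=a\big(w,\ \pi_Rv'+\pi_\delta(v-v')\big).$$

Consider the martingale problem of Lemma 7 for this $\tilde a$. On each grid interval $(s,s']$ it has the form (3), with $b'=0$ and the $\mathcal F_s$-measurable data

$$\sigma_0(w)=a(w,\pi_RX_{w^-})^{1/2},\qquad b(w,v)=\sigma_0(w)^{-1}\,\tilde a(w,v,X_{w^-})\,\sigma_0(w)^{-1}-I .$$

The hypotheses on the ball of radius $R+1$ give $\|b\|\le C_R\delta^\gamma$ and

$$\|b(w,v)-b(w,\bar v)\|\le C_R\min(2\delta,|v-\bar v|)^\gamma\le2C_R\,\delta^{\gamma/2}|v-\bar v|^{\gamma/2}.$$

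So Proposition 4 applies with exponent $\gamma/2$, with $\theta=2C_R\delta^{\gamma/2}$, and with a deterministic $\rho$ that does not depend on $\delta$ or $N$. Choose $\delta=\delta(R)$ so that $C_0\theta<1$. By Proposition 3 and induction over the grid, the martingale problem has at most one solution law, for every $N$.

Now take two continuous weak solutions of (1). For each of them, let $S$ be the first time $t$, capped at $T$, at which

$$\max_x|X_{(t,x)}|\ge R\qquad\text{or}\qquad\max_x|X_{(t,x)}-X_{(t^-,x)}|\ge\delta(R).$$

This time is admissible. Paths are bounded and uniformly continuous on the compact set $Z$. Given $\varepsilon>0$, we can therefore choose first $R$ and then $N$ so that $\mathbb P(S<T)\le\varepsilon$ for both solutions. By Lemma 7 their laws differ by at most $2\varepsilon$. Since $\varepsilon$ is arbitrary, they coincide. ∎
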